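\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Ramsey Graphs from the Elliptic Quadric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Choose points at random from an elliptic quadric in seven-dimensional projective
space over a finite field, and join two of them when they are orthogonal. We show
that this graph has a subgraph on $\Omega(t^3/\log^2 t)$ vertices in which no
triangle lies in two copies of $K_4$ and any two disjoint sets of $t$ vertices are
joined by an edge. This matches the known upper bound and gives
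$R(K_5-e,K_t)=\Theta(t^3/\log^2 t)$. To our knowledge it is the first
determination of the order of magnitude of $R(H,K_t)$ for a graph $H$ containing
$K_4$. The construction also yields $K_4$-free graphs, and shows that
$R(K_4,K_{t,t})=t^{3-o(1)}$.
\end{abstract}

\section{Introduction}

Let $q$ be an odd prime, let $a$ be a non-square in $\F_q$, and equip $\F_q^8$ with
the quadratic form
\[ Q(x)=x_1x_2+x_3x_4+x_5x_6+x_7^2-ax_8^2 . \]
The \textbf{elliptic quadric} $\cP$ is the set of one-dimensional subspaces on which
$Q$ vanishes. We call its elements \textbf{points}, and let $\Gamma$ be the graph
that joins two distinct points when they are orthogonal. This graph has about $q^6$
vertices and density about $1/q$. Form a set $S$ by taking each point independently
with probability $\rho$. We study the cliques and the independent sets of
$\Gamma[S]$ when $\rho$ is close to $q^{-3}$.

The motivation comes from Ramsey theory. Write $R(H,F)$ for the least $N$ such that
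every graph on $N$ vertices contains $H$ or has a complement containing $F$, and put
$R(s,t)=R(K_s,K_t)$. Ajtai, Koml\'os and Szemer\'edi \cite{aks} proved that
$R(s,t)=O(t^{s-1}/\log^{s-2}t)$ for fixed $s$. Kim \cite{kim} showed that this is the
right order for $s=3$, and Bohman \cite{boh} showed that the triangle-free process
attains it. In the same paper Bohman used the $K_4$-free process to prove
$R(4,t)=\Omega(t^{5/2}/\log^2t)$.

Later progress has come from finite geometry. Mattheus and Verstra\"ete \cite{mv}
proved $R(4,t)=\Omega(t^3/\log^4t)$, and Brada\v{c} \cite{bra} found the exponent of
$t$ for every $s$. Two preprints of OpenAI \cite{oa1,oa2} found the exponent of
$\log t$ for $s\ge5$, from which Chen \cite{chen} and Lin and Zhang \cite{lz} deduced
that $R(4,t)=t^3/(\log t)^{2+o(1)}$. These results leave the order of magnitude open,
and we know of no graph $H\supseteq K_4$ for which the order of $R(H,K_t)$ has been
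found.

Let $B_\ell$ consist of a triangle and $\ell$ further vertices, each joined to the
three vertices of the triangle. Thus $B_1=K_4$, and $B_2=K_5-e$ is a pair of copies
of $K_4$ sharing a triangle. Li, Rousseau and Zang \cite{lrz} proved that for fixed
$\ell\ge 1$
\begin{equation}\label{eq:upper}
R(B_\ell,K_t)\le(\ell+o(1))\frac{t^3}{\log^2t}.
\end{equation}
Our first result is that (\ref{eq:upper}) has the right order as soon as $\ell\ge2$.

\begin{theorem}\label{thm:book}
For each fixed $\ell\ge2$, both $R(B_\ell,K_t)$ and $R(B_\ell,K_{t,t})$ are
$\Theta(t^3/\log^2t)$. In particular,
\[ R(K_5-e,K_t)=\Theta\left(\frac{t^3}{\log^2t}\right). \]
\end{theorem}

\noindent
The statement about $K_{t,t}$ says that our graphs have an edge between any two
disjoint $t$-sets, which is more than having no large independent set. We can keep
this property while excluding $K_4$ itself.

\begin{theorem}\label{thm:k4}
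There are constants $c_1,c_2>0$ such that for large $t$
\[ c_1\frac{t^3}{\log^{12}t}\le R(K_4,K_{t,t})\le c_2\frac{t^3}{\log^2t}. \]
\end{theorem}

\noindent
For $R(B_\ell,K_t)$, Theorem~\ref{thm:book} removes the factor $(\log t)^{o(1)}$ left
by \cite{chen,lz}. In Theorem~\ref{thm:k4} the gain is a power of $t$: the best
earlier lower bound that we know is $t^{5/2-o(1)}$, from the deletion method. We do
not determine the order of $R(4,t)$. The calculation below shows where the
construction falls short of this.

In a binomial random graph with $N$ vertices and density $1/q$, an edge lies in about
$N^2/q^5$ copies of $K_4$. These become unavoidable at $N=q^{5/2}$, which explains the
exponent reached by the $K_4$-free process. In $\Gamma$ every clique lies in a plane
contained in the quadric. An edge lies in about $q^2$ such planes, and if $|S|=N$
then each of them has about $N/q^4$ further points of $S$ on average. So a typical
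edge of $\Gamma[S]$ lies in about
\[ \frac{N^2}{q^6}\ \text{ copies of }K_4\qquad\text{and}\qquad
\frac{N^3}{q^{10}}\ \text{ copies of }K_5-e . \]
The first count is smaller by a factor $q$ than in the binomial graph. Hence deleting
edges, in the manner of Erd\H{o}s \cite{erd}, is feasible up to $N=q^3$. The value
needed for Theorem~\ref{thm:book} is $N=q^3\log q$. There the copies of $K_5-e$ are
still rare, but a typical edge lies in about $\log^2q$ copies of $K_4$, and our
deletion procedure loses logarithms when it removes them.

The main work is to show that the independent sets of $\Gamma[S]$ have size
$O(q\log q)$. Bounding independent sets in a random subset of a pseudorandom graph by
counting them is the approach of Alon and R\"odl \cite{ar} and of Mubayi and
Verstra\"ete \cite{muv}. The usual count, which goes back to Kleitman and Winston
\cite{kw}, places each independent set in one of $\exp(O(q\log^2q))$ containers of size
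$O(q^4)$. This gives only the bound $O(q\log^2q)$. We show that far fewer containers
of that size are needed, and that the number grows only as the containers shrink.

\begin{theorem}\label{thm:containers}
There are absolute constants $\gamma,K>0$ such that for large $q$ there are families
$\cX_1,\cX_2,\dots$ of subsets of $\cP$ with the following properties.
\begin{itemize}
\item[(i)] $|\cX_D|\le\exp(KDq\log q)$, and $|X|\le11e^{-D/2}q^4$ for each $X\in\cX_D$.
\item[(ii)] Let $k\ge Kq\log q$, and let $A_1,A_2$ be disjoint sets of $k$ points with
at most $\gamma k^2/q$ edges between them. Then some member of some $\cX_D$ contains at
least $k/16$ points of $A_1\cup A_2$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:random}
There is an absolute constant $K'$ such that if $\rho\le q^{-3}\log q$ then
asymptotically almost surely any two disjoint sets $A_1,A_2\subseteq S$, each of size at
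least $K'q\log q$, are joined by at least $\gamma|A_1||A_2|/q$ edges.
\end{theorem}

\noindent
We prove Theorem~\ref{thm:containers} by giving short descriptions of pairs of sets
with few edges between them. Two ideas are taken from \cite{oa1,oa2}. One is to draw a
few independent Poisson samples from such a set and score each point by the hyperplanes
through it that the samples miss. The other is to shorten a description by repeating
it. None of the results of those papers is used. The new feature is that on the
elliptic quadric a second moment calculation already gains a factor $q$, so that
nothing is lost but constants.

Section~\ref{sec:prelim} collects the facts we need about the quadric.
Section~\ref{sec:pairs} constructs the short descriptions, and
Section~\ref{sec:indep} uses them to prove Theorems~\ref{thm:containers}
and~\ref{thm:random}. In Section~\ref{sec:delete} we delete edges and obtain
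Theorems~\ref{thm:book} and~\ref{thm:k4}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are natural and $q$ is always sufficiently large. Constants implied by
$O(\cdot)$ and $\Omega(\cdot)$ in the proofs are absolute. Dimension means vector space
dimension.

A subspace is \textbf{singular} if $Q$ vanishes on it. By a \textbf{line} or a
\textbf{plane} we mean a singular subspace of dimension 2 or 3, respectively. Pairwise
orthogonal points span a singular subspace. For a point $y$, let $y^\perp$ be the set
of points orthogonal to $y$; it includes $y$. The following facts are standard (see
\cite[Chapter 2]{bvm}).
\begin{itemize}
\item[(a)] There are $n=(q^2+q+1)(q^4+1)$ points, at most $2q^9$ lines and at most
$2q^9$ planes. Each line lies in $q^2+1$ planes.
\item[(b)] No singular subspace has dimension 4. Hence a point orthogonal to a plane
lies in that plane.
\item[(c)] $\Gamma$ is regular of degree $q(q+1)(q^3+1)$, and its other eigenvalues are
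$q^2-1$ and $-q^3-1$.
\end{itemize}
A nonzero quadratic polynomial on $\F_q^j$ has at most $2q^{j-1}$ zeros. So we also have
\begin{itemize}
\item[(d)] A subspace of dimension $j$ that is not singular contains at most $4q^{j-2}$
points.
\end{itemize}

Put $\pi=|y^\perp|/n$, and note that $1/(q+1)<\pi<1/q$. Let $\Xi$ be the symmetric
matrix indexed by $\cP$ with entries
\[ \Xi(x,y)=\pi^{-1}\mathbf 1[x\in y^\perp]-1 . \]
It annihilates constant vectors, and by (c) its remaining eigenvalues are $q^2/\pi$ and
$-q^3/\pi$. With $J$ the all-ones matrix, it follows that
$\Xi^2=\pi^{-1}(q^2-q^3)\Xi+\pi^{-2}q^5(I-J/n)$. Therefore
\begin{equation}\label{eq:xi}
\|\Xi\|\le2q^4,\qquad \Xi^2(x,x)=O(q^7),\qquad |\Xi^2(x,y)|=O(q^5)\ \text{ for }x\ne y .
\end{equation}

A \textbf{measure} will mean a probability measure on $\cP$, viewed as a vector. For a
measure $\mu$ define $\lambda_\mu(y)=\mu(y^\perp)/\pi$. Then $\lambda_\mu-1=\Xi\mu$, and
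$\|\mu\|_2^2\le\|\mu\|_\infty$, so
\begin{equation}\label{eq:var}
\sum_y(\lambda_\mu(y)-1)^2\le4q^8\|\mu\|_\infty
\qquad\text{and}\qquad
\left|\{y:\lambda_\mu(y)\le\tfrac12\}\right|\le16q^8\|\mu\|_\infty .
\end{equation}
Let $D$ be a positive integer. We call $\mu$ \textbf{$D$-flat} if
$\|\mu\|_\infty\le e^Dq^{-4}$. Two $D$-flat measures $\mu,\nu$ form a
\textbf{$D$-sparse pair} if $\lambda_\mu\le1/100$ on $\supp\nu$ and
$\lambda_\nu\le1/100$ on $\supp\mu$.

We count sets by encoding them. Each set constructed below is recovered from a string
of bits by a decoding rule that depends only on $q$, and its \textbf{cost} is the length
of that string. At most $2^{b+1}$ sets have cost at most $b$. The cost of a set
\textbf{given $U$} is the number of extra bits needed when the set $U$ is already known.
Naming an element of a known set $U$ takes $O(\log(2|U|))$ bits.

Finally, we use two tail bounds. If $Y$ is a sum of independent indicators and $h$ is a
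positive integer then
\begin{equation}\label{eq:tail}
\Pr(Y\ge h)\le\frac{(\E Y)^h}{h!}\le\left(\frac{e\,\E Y}{h}\right)^h .
\end{equation}
If $Y$ is the average of $h$ independent variables with values in $[0,1]$, then
Hoeffding's inequality bounds each of $\Pr(Y\ge\E Y+u)$ and $\Pr(Y\le\E Y-u)$ by
$e^{-2hu^2}$.

\section{Sparse Pairs}\label{sec:pairs}

This section proves the following lemma. Its point is that the cost is linear in $D$.

\begin{lemma}\label{lem:key}
There is an absolute constant $K_1\ge1$ with the following property. Let
$1\le D\le2\log q$, let $(\mu,\nu)$ be a $D$-sparse pair and let $A\subseteq\supp\nu$.
Then there is a set $W\subseteq\cP$ of cost at most $K_1Dq\log q$ such that
\[ |W|\le e^{K_1D}q^4\qquad\text{and}\qquad|A\setminus W|\le e^{-5D}|A| . \]
\end{lemma}

\noindent
About $q\log q$ samples from $\mu$ would identify such a set, since points of $A$ are
orthogonal to unusually few of them. Naming each sample from scratch is too expensive.
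We therefore first use $O(q)$ samples to locate a small set carrying part of $\mu$.
Further samples from that set can then be named with $O(D)$ bits each.

\subsection{Overlaps}

For a measure $\mu$ put $\lambda_\mu(y,z)=\mu(y^\perp\cap z^\perp)/\pi$.

\begin{lemma}\label{lem:overlap}
If $\mu$ is $D$-flat then for every point $y$
\[ \sum_z\lambda_\mu(y,z)^5=O\left(q\,(e^D+\lambda_\mu(y))^5\right). \]
\end{lemma}

\begin{proof}
Let $m(x)=\mu(x)/\pi$ for $x\in y^\perp$, and $m(x)=0$ otherwise. The total mass of $m$
is $\lambda_\mu(y)$, and $m(x)\le2e^Dq^{-3}$ for all $x$. Expanding the fifth power,
\[ \sum_z\lambda_\mu(y,z)^5=\sum_{x_1,\dots,x_5}m(x_1)\cdots m(x_5)\,
\left|x_1^\perp\cap\dots\cap x_5^\perp\right| . \]
Consider the tuples whose span has dimension $i$. The orthogonal complement of the span
has dimension $8-i$, and it is not singular. For $i\le4$ this is immediate from (b). For
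$i=5$ a singular complement would be a plane, and by (b) it would contain
$x_1,\dots,x_5$, which is impossible. By (d), the last factor above is at most
$4q^{6-i}$.

By (b) and (d), a subspace of dimension at most 4 contains at most $4q^2$ points, so its
$m$-mass is at most $8e^D/q$. In each tuple under consideration, $5-i$ entries lie in
the span of their predecessors. Hence these tuples have total weight at most
$2^5\lambda_\mu(y)^i(8e^D/q)^{5-i}$. Multiply by $4q^{6-i}$ and sum over $i$.
\end{proof}

\subsection{Locating part of a measure}

\begin{lemma}\label{lem:step}
There is an absolute positive integer $K_0$ with the following property. Let
$1\le D\le\sqrt q$ and let $\mu$ be $D$-flat. Suppose that $U\subseteq\cP$ contains at
least $e^{-D}q^4$ points $y$ with $\lambda_\mu(y)\le1/2$. Then there is a set $U'$, of
cost $O(q\log q)$ given $U$, such that
\[ \mu(U')\ge e^{-K_0D}\qquad\text{and}\qquad|U'|\le e^{K_0D}\max\{q^4,|U|/q\} . \]
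\end{lemma}

\begin{proof}
Write $\lambda=\lambda_\mu$. Let $T_1,\dots,T_5$ be independent random sets, each
containing each point $x$ independently with probability $1-e^{-\mu(x)/\pi}$. Define
\[ \varphi_j(y)=\mathbf 1[T_j\cap y^\perp=\emptyset]-e^{-1},\qquad
w(y)=\mathbf 1[y\in U]\prod_{j=1}^5\varphi_j(y),\qquad F=-\Xi w . \]
Set $\tau=10^{-5}e^{-D}q^4$ and $U'=\{x:F(x)\ge\tau\}$. This set is determined by $U$,
$D$ and $T_1,\dots,T_5$.

The mean of $\varphi_j(y)$ is $g(y)=e^{-\lambda(y)}-e^{-1}$. It has the sign of
$1-\lambda(y)$, it satisfies $|g(y)|\le|1-\lambda(y)|$, and it exceeds $1/5$ when
$\lambda(y)\le1/2$. Therefore
\begin{equation}\label{eq:first}
\E\sum_x\mu(x)F(x)=\sum_{y\in U}(1-\lambda(y))g(y)^5\ge2\tau .
\end{equation}

\begin{claim}\label{cl:second}
We have
\[ \E\sum_xF(x)^2=O\left(e^{5D}(q^{12}+q^7|U|)\right)\qquad\text{and}\qquad
\E\sum_x\mu(x)F(x)^2=O\left(e^{5D}q^8\right). \]
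\end{claim}

\begin{proof}
The covariance of $\varphi_j(y)$ and $\varphi_j(z)$ is
\[ c(y,z)=e^{-\lambda(y)-\lambda(z)}\left(e^{\lambda(y,z)}-1\right). \]
Since $\lambda(y,z)\le\lambda(z)$ and $e^u-1\le ue^u$, we have
$0\le c(y,z)\le e^{-\lambda(y)}\lambda(y,z)$. As $e^D+\lambda(y)\le e^{D+\lambda(y)}$,
Lemma~\ref{lem:overlap} gives
\begin{equation}\label{eq:rows}
\sum_zc(y,z)^5=O(e^{5D}q)\qquad\text{for every }y .
\end{equation}

The matrix $\E\,ww^{T}$ has entries $(g(y)g(z)+c(y,z))^5$ on $U\times U$ and vanishes
elsewhere. Write it as $M_1+M_2$, where $M_2$ has entries $c(y,z)^5$ on $U\times U$ and
vanishes elsewhere. Then
\[ \E F(x)^2=(\Xi M_1\Xi)(x,x)+(\Xi M_2\Xi)(x,x). \]

By the binomial theorem, $M_1$ is a sum of entrywise products of positive semidefinite
matrices, so it is positive semidefinite. Since $g(y)^2+c(y,y)=\E\varphi_1(y)^2\le1$, we
have $M_1(y,y)\le5g(y)^2$. Hence $\tr M_1\le20e^Dq^4$ by (\ref{eq:var}), and
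\[ \tr(\Xi M_1\Xi)\le\|\Xi\|^2\tr M_1=O(e^Dq^{12}). \]
The diagonal entries of $\Xi M_1\Xi$ are nonnegative, so their sum weighted by $\mu$ is
$O(e^{2D}q^8)$.

For $M_2$ we use the entries of $\Xi^2$ in place of its norm; this is where we gain a
factor $q$. By (\ref{eq:xi}), (\ref{eq:rows}) and $c(y,y)\le1$,
\[ \tr(\Xi M_2\Xi)=\sum_{y,z\in U}\Xi^2(y,z)c(y,z)^5
\le|U|\cdot O\left(q^7+q^5\cdot e^{5D}q\right). \]
Also, $M_2$ is symmetric with nonnegative entries, so (\ref{eq:rows}) gives
$\|M_2\|=O(e^{5D}q)$. Thus for every $x$
\[ (\Xi M_2\Xi)(x,x)\le\|M_2\|\,\Xi^2(x,x)=O(e^{5D}q^8). \]
Adding the contributions of $M_1$ and $M_2$ proves both estimates.
\end{proof}

Let $x$ be drawn from $\mu$ independently of the sets $T_j$, and put
$\beta=\E\mu(U')=\Pr(F(x)\ge\tau)$. By (\ref{eq:first}) and the Cauchy--Schwarz
inequality, $2\tau\le\tau+(\beta\,\E F(x)^2)^{1/2}$. Claim~\ref{cl:second} now gives
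\[ \beta=\Omega(e^{-7D})\qquad\text{and}\qquad
\E|U'|\le\tau^{-2}\,\E\sum_xF(x)^2=O\left(e^{7D}(q^4+|U|/q)\right). \]
The event $\mu(U')\ge\beta/2$ has probability at least $\beta/2$. The event
$|U'|>4\E|U'|/\beta$ has probability at most $\beta/4$. Since $\E|T_j|\le q+1$, the
probability that some $T_j$ has more than $10q$ points is at most $5e^{-q}<\beta/4$ by
(\ref{eq:tail}). So there is an outcome in which the first event holds and the other two
fail. For this outcome $U'$ has all the required properties.
\end{proof}

Two applications of Lemma~\ref{lem:step} take us from all of $\cP$ down to a set of size
about $q^4$. Repeating the second application covers half of $\mu$.

\begin{lemma}\label{lem:pieces}
Let $1\le D\le2\log q$ and let $(\mu,\nu)$ be a $D$-sparse pair. There are finitely many
measures $\mu_i$, and positive numbers $p_i$ with sum 1, such that
$\sum_ip_i\mu_i\le2\mu$ pointwise. Moreover, each $\mu_i$ satisfies
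$\|\mu_i\|_\infty\le e^{O(D)}q^{-4}$ and is supported on a set $U_i$ of size at most
$e^{O(D)}q^4$ and cost $O(q\log q)$.
\end{lemma}

\begin{proof}
The support of $\mu$ has at least $e^{-D}q^4$ points, and $\lambda_\nu\le1/100$ on it. So
Lemma~\ref{lem:step} applies to $\nu$ with $U=\cP$. It gives a set $U^*$ of cost
$O(q\log q)$ with $|U^*|\le2e^{K_0D}q^5$ and $\nu(U^*)\ge e^{-K_0D}$. Put $D'=(K_0+1)D$.
As $\nu$ is $D$-flat, $U^*$ contains at least $e^{-D'}q^4$ points of $\supp\nu$.

Suppose that $U_1,\dots,U_{i-1}$ have been chosen, and let $R$ be the complement of their
union. If $\mu(R)<1/2$, stop. Otherwise let $\mu'$ be $\mu$ conditioned on $R$. Then
$\mu'\le2\mu$, so $\mu'$ is $D'$-flat and $\lambda_{\mu'}\le1/50$ on $\supp\nu$. Apply
Lemma~\ref{lem:step} to $\mu'$ and $U^*$ with parameter $D'$, and call the resulting set
$U_i$. Then
\[ |U_i|\le2e^{K_0(D+D')}q^4\qquad\text{and}\qquad\mu(R\cap U_i)\ge\tfrac12e^{-K_0D'} . \]
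The set $U_i$ is decoded from $U^*$ and its own five samples, without reference to
$U_1,\dots,U_{i-1}$. So its cost is $O(q\log q)$. Let $\mu_i$ be $\mu$ conditioned on
$R\cap U_i$, and let $m_i=\mu(R\cap U_i)$.

The procedure stops after finitely many steps, with $\sum_im_i>1/2$ and
$\sum_im_i\mu_i\le\mu$. Take $p_i=m_i/\sum_jm_j$.
\end{proof}

\subsection{Testing points}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Take $\mu_i$, $p_i$ and $U_i$ from Lemma~\ref{lem:pieces}. A \textbf{test of type $i$} is
a list of $q$ independent samples from $\mu_i$. It \textbf{hits} a point $y$ if one of
its entries lies in $y^\perp$. This happens with probability
\[ h_i(y)=1-\left(1-\pi\lambda_{\mu_i}(y)\right)^q\le\lambda_{\mu_i}(y). \]
Note also that $h_i(y)>0.3$ whenever $\lambda_{\mu_i}(y)>1/2$.

Put $r=400D$. Choose types $i_1,\dots,i_r$ independently with probabilities $p_i$, and
let $h(y)$ be the average of $h_{i_1}(y),\dots,h_{i_r}(y)$. For $y\in A$ we have
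$\E h(y)\le2\lambda_\mu(y)\le0.02$, so Hoeffding's inequality gives
$\Pr(h(y)>0.1)\le e^{-5D}$. Fix a choice of types for which at most $e^{-5D}|A|$ points
of $A$ have $h(y)>0.1$.

Now draw $\lceil500r^{-1}\log q\rceil$ independent tests for each of $i_1,\dots,i_r$. The
total number of tests is between $500\log q$ and $1300\log q$. For a given $y$, the
proportion of tests that hit $y$ differs from $h(y)$ by at least $0.1$ with probability
at most $2q^{-10}$. Since $n\le2q^6$, we may fix the tests so that this happens for no
$y$. Let $W$ be the set of points hit by at most a fifth of the tests.

Every point with $h(y)\le0.1$ lies in $W$, so $|A\setminus W|\le e^{-5D}|A|$. Every point
of $W$ has $h(y)<0.3$, and hence has $\lambda_{\mu_{i_j}}(y)\le1/2$ for some $j$. By
(\ref{eq:var}) this gives $|W|\le16re^{O(D)}q^4=e^{O(D)}q^4$.

To describe $W$, first give the sets $U_{i_1},\dots,U_{i_r}$. This takes $O(Dq\log q)$
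bits. Then name the $O(q\log q)$ entries of the tests. Each lies in one of these known
sets of size $e^{O(D)}q^4$, so naming it directly would take $O(\log q)$ bits. The saving
to $O(D)$ bits per entry, promised above, comes from the next claim.

\begin{claim}\label{cl:cheap}
The tests can be chosen so that, given $U_{i_1},\dots,U_{i_r}$, all their entries can be
named with $O(Dq\log q)$ bits in total.
\end{claim}

\begin{proof}
We use rejection sampling against lists that the decoder knows. Fix $L=e^{O(D)}$ such
that $|U_i|\,\|\mu_i\|_\infty\le L$ for all $i$. For each nonempty set $U\subseteq\cP$ and
each possible position $v$ of an entry in the sequence of tests, let $\Lambda(U,v)$ be an
infinite list of independent uniform points of $U$. To generate the entry in position $v$,
of type $i$, read through $\Lambda(U_i,v)$. Accept each point $x$ with probability
$|U_i|\mu_i(x)/L$, and stop at the first point accepted. The accepted points have the
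required joint distribution. The index of each in its list is geometric with mean $L$.
Write the indices in a self-delimiting binary code. By Jensen's inequality the expected
total length is $O(Dq\log q)$. By Markov's inequality, with probability at least $1/2$ the
total length is $O(Dq\log q)$ and the tests also have the property required above.

It remains to make the lists part of the decoding rule. The outcome we want is that, for
every point $y$, the proportion of tests hitting $y$ is within $0.1$ of $h(y)$. Round each
$h(y)$ down to a multiple of $q^{-1}$, and call an \textbf{instance} the data consisting of
$D$, the sets $U_{i_1},\dots,U_{i_r}$ and this rounded function. There are at most
$\exp(q^7)$ instances. For each instance that arises, fix one choice of measures giving
rise to it. Run the sampling above for these measures, asking for accuracy $0.09$ in
place of $0.1$. The failure probability at a given $y$ is then at most $2q^{-8}$, so the
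success probability is still at least $1/2$. Accuracy $0.09$ for the fixed measures gives
accuracy better than $0.1$ for every choice of measures with the same instance.

Now take $2q^7$ independent copies of the whole system of lists, with independent
acceptance decisions. The probability that some instance fails for every copy is at most
$\exp(q^7)\,2^{-2q^7}<1$. Fix copies for which no instance fails, and make them part of the
decoding rule. They depend only on $q$. The description names a successful copy, using
$O(\log q)$ bits, and then gives the indices.
\end{proof}

Thus $W$ has cost $O(Dq\log q)$, and the lemma follows.
\end{proof}

\section{Independent Sets}\label{sec:indep}

We now prove Theorem~\ref{thm:containers}. Put $\delta=10^{-5}/K_1$ and
$\gamma=\delta/2$. The constant $K$ will be large in terms of $K_1$, and in particular
$K\ge10^5$. Let $A_1,A_2$ be as in (ii). Discard from each set the points with more than
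$\delta k/q$ neighbours in the other. At least $k/2$ points remain in each. From now on
$A_1$ and $A_2$ denote what remains; they will shrink further as we proceed.

The proof runs in rounds. At the start of a round we have a positive integer $E$ and sets
$W_i\supseteq A_i$, for $i=1,2$, such that
\begin{equation}\label{eq:state}
k/4\le|A_i|\le k,\qquad|W_i|\le e^{K_1E}q^4,\qquad
W_i\text{ has cost at most }K_1Eq\log q .
\end{equation}
In the first round $W_1=W_2=\cP$ and $E=\lceil3\log q\rceil$.

Each round uses a weighted form of the Kleitman--Winston algorithm. Start with weight
functions $w_i=\mathbf 1_{W_i}$. At any time write $Z_i=\sum_xw_i(x)$ and $\mu_i=w_i/Z_i$.
Look for a pair $(i,x)$ with
\[ w_i(x)>0\qquad\text{and}\qquad\lambda_{\mu_{3-i}}(x)>1/100 . \]
If there is none, stop. Otherwise take the first such pair in a fixed order and set
$w_i(x)=0$. If $x\in A_i$, also \textbf{record} $(i,x)$ and halve $w_{3-i}$ on $x^\perp$.
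Then repeat. The entire run can be reconstructed from $W_1$, $W_2$ and the recorded pairs.

\begin{claim}\label{cl:run}
The masses $Z_1,Z_2$ stay positive, and the algorithm stops. Let $f$ be the number of
recorded pairs, and let $D$ be the least positive integer such that the final masses are
both at least $e^{-D}q^4$. Then at the end of the run:
\begin{itemize}
\item[(1)] $(\mu_1,\mu_2)$ is a $D$-sparse pair, and the unrecorded points of $A_i$ lie in
$\supp\mu_i$;
\item[(2)] $f\le800q(K_1E+D)$;
\item[(3)] for each $i$, at least $k/16$ points of $A_i$ have $w_i(x)\ge e^{-16\delta f/q}$;
\item[(4)] $\min\{Z_1,Z_2\}\le11e^{-D}q^4$.
\end{itemize}
\end{claim}

\begin{proof}
Consider a time at which $f\le k/8$ pairs have been recorded. Each record multiplies one of
the masses by at most $1-\pi/200\le e^{-1/(400q)}$, so
\begin{equation}\label{eq:mass}
Z_1Z_2\le|W_1||W_2|\,e^{-f/(400q)} .
\end{equation}
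Each record halves the weights of at most $\delta k/q$ points of $A_i$. So at most $k/16$
points of $A_i$ have been halved more than $16\delta f/q$ times. A point of $A_i$ receives
weight zero only when it is recorded. Hence at least $k/4-k/8-k/16=k/16$ points of $A_i$
have weight at least $e^{-16\delta f/q}$. In particular $Z_i\ge e^{-16\delta f/q}>0$.

Comparing this with (\ref{eq:mass}) and using $32\delta\le1/800$, we get
$f\le1600q\log n\le10^4q\log q<k/8-1$. Thus the number of records never exceeds $k/8$, the
masses stay positive, and (3) holds. Each step shrinks a support, so the algorithm stops.

Statement (1) follows from the stopping rule and $\|\mu_i\|_\infty\le1/Z_i$. Statement (2)
follows from (\ref{eq:mass}) and (\ref{eq:state}). If $D\ge2$ then (4) holds by the
minimality of $D$. If $D=1$, use (\ref{eq:var}) to get
$Z_2\le|\supp\mu_2|\le16q^8/Z_1$, so that $\min\{Z_1,Z_2\}\le4q^4$.
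\end{proof}

What we do next depends on how $D$ compares with $E$.

\medskip
\noindent\textbf{Case 1.} $D<E/2$.

\smallskip\noindent
Remove the recorded points from $A_1$ and $A_2$. For each $i$, apply Lemma~\ref{lem:key} to
the pair $(\mu_{3-i},\mu_i)$ and the set $A_i$. Let $W_i$ be the set it provides, replace
$A_i$ by $A_i\cap W_i$, and begin a new round with $D$ in place of $E$.

The parameter $E$ more than halves from each round to the next. So Case 1 occurs finitely
often, always with $D\le2\log q$, and the values of $E$ sum to at most $7\log q$. By (2),
the total number of points removed from $A_i$ in all occurrences of Case 1 is at most
\[ 1600K_1q\cdot7\log q+k\sum_{D\ge1}e^{-5D}\le k/4 \]
provided that $K$ is large. Hence (\ref{eq:state}) holds at the start of every round.

\medskip
\noindent\textbf{Case 2.} $D\ge E/2$.

\smallskip\noindent
Now (2) gives $f\le2400K_1Dq$, and so $16\delta f/q\le D/2$. Choose $i$ with $Z_i$ smallest,
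and put
\[ X=\{x:w_i(x)\ge e^{-D/2}\} . \]
By (3), $X$ contains at least $k/16$ points of $A_i$. By (4),
$|X|\le e^{D/2}Z_i\le11e^{-D/2}q^4$. The set $X$ is determined by $W_1$, $W_2$, the recorded
pairs, $i$ and $D$. Since $E\le2D$, its cost is $O(Dq\log q)$.

\medskip
Case 2 must eventually occur. Let $\cX_D$ be the family of all sets $X$ that arise in Case 2
with the given value of $D$, over all $k$, $A_1$ and $A_2$. The bound on the cost gives (i)
when $K$ is large, and Theorem~\ref{thm:containers} is proved.

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Let $K'=\max\{64K,500\}$ and $k=\lceil K'q\log q\rceil$. For $X\in\cX_D$ we have
$\E|X\cap S|\le11e^{-D/2}q\log q$. Since $176e<500$, it follows from (\ref{eq:tail}) that
\[ \Pr(|X\cap S|\ge k/16)\le e^{-Dk/32}\le\exp(-2KDq\log q). \]
Summing over $X$ and $D$, we find that asymptotically almost surely no member of any $\cX_D$
contains $k/16$ points of $S$. By Theorem~\ref{thm:containers}, any two disjoint $k$-subsets
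of $S$ are then joined by more than $\gamma k^2/q$ edges. The statement for larger sets
follows by averaging over their $k$-subsets.
\end{proof}

\section{Deleting Edges}\label{sec:delete}

We prove Theorems~\ref{thm:book} and~\ref{thm:k4} together. Let $j\in\{2,3\}$; the graph to
be avoided is $B_{j-1}$, which has $j+2$ vertices. Take
\[ \rho=q^{-3}\log q\ \text{ if }j=3,\qquad\qquad\rho=q^{-3}\ \text{ if }j=2 . \]
A plane is \textbf{heavy} for a line $L$ if it contains $L$ and at least $j$ points of
$S\setminus L$. Each edge of $\Gamma[S]$ spans a line. Two distinct edges \textbf{conflict} if
they span the same line, or if some plane is heavy for both of their lines.

\begin{claim}\label{cl:free}
A subgraph of $\Gamma[S]$ with no two conflicting edges contains no copy of $B_{j-1}$.
\end{claim}

\begin{proof}
Suppose that there is a copy. If a third vertex of the copy lay on the line spanned by one of
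its edges $uv$, then this vertex would be adjacent in the copy to $u$ or to $v$, and two edges
would span the same line. So this does not happen. In particular, the central triangle of the
copy spans a plane. By (b), the remaining vertices lie in that plane. The plane is therefore
heavy for the line of every edge of the copy, and any two of these edges conflict.
\end{proof}

\begin{claim}\label{cl:degree}
Asymptotically almost surely each edge conflicts with at most $\Delta$ others, where
$\Delta=360$ if $j=3$ and $\Delta=36\lceil\log q\rceil$ if $j=2$.
\end{claim}

\begin{proof}
The expected number of points of $S$ in a plane is at most $2q^{-1}\log q$. By (\ref{eq:tail})
and (a), asymptotically almost surely no plane has 10 points of $S$. Then each plane, and each
line, contains at most 36 edges.

The $q^2+1$ planes through a line $L$ are disjoint outside $L$, so they are heavy for $L$
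independently, each with probability at most $(q^2\rho)^j$. If $j=3$, the expected number of
heavy planes is at most $2q^{-1}\log^3q$, and the probability that there are at least 10 is
$o(q^{-9})$. If $j=2$, the expected number is at most 2, and the probability that there are at
least $\lceil\log q\rceil$ is again $o(q^{-9})$. A union bound over the lines finishes the proof.
\end{proof}

Fix a set $S$ that satisfies the conclusions of Theorem~\ref{thm:random} and
Claim~\ref{cl:degree} and has $|S|=(1+o(1))\rho q^6$. Mark each edge of $\Gamma[S]$ independently
with probability $1/(\Delta+1)$. Let $G$ be the graph on $S$ formed by the marked edges that
conflict with no marked edge. By Claim~\ref{cl:free}, $G$ contains no copy of $B_{j-1}$. Each edge
of $\Gamma[S]$ belongs to $G$ with probability at least $1/(3(\Delta+1))$.

Let $t\ge K'q\log q$, and let $A_1,A_2$ be disjoint $t$-subsets of $S$. They are joined by at least
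$\gamma t^2/q$ edges of $\Gamma$. From these we can greedily choose at least
$\gamma t^2/(q(\Delta+1)^2)$ edges, no two of which conflict with each other or with a common edge.
The chosen edges belong to $G$ independently. Hence
\[ \Pr(G\text{ has no edge between }A_1\text{ and }A_2)
\le\exp\left(-\frac{\gamma t^2}{3q(\Delta+1)^3}\right). \]
There are at most $|S|^{2t}\le\exp(8t\log q)$ choices of $A_1$ and $A_2$. So there is an absolute
constant $C$ such that, whenever
\begin{equation}\label{eq:t}
t\ge C(\Delta+1)^3q\log q ,
\end{equation}
some outcome $G$ has an edge between every two disjoint $t$-sets. This gives
$R(B_{j-1},K_{t,t})>|S|$.

Given a large $t$, let $q$ be the largest prime satisfying (\ref{eq:t}), and apply Bertrand's
postulate. For $j=3$ we get $q=\Theta(t/\log t)$ and
\[ R(B_2,K_{t,t})>(1+o(1))q^3\log q=\Omega(t^3/\log^2t). \]
For $j=2$ we get $q=\Theta(t/\log^4t)$ and
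\[ R(K_4,K_{t,t})>(1+o(1))q^3=\Omega(t^3/\log^{12}t). \]
Finally, $B_2\subseteq B_\ell$ for $\ell\ge2$, and $R(H,K_{t,t})\le R(H,K_{2t})$ for every $H$.
Together with (\ref{eq:upper}), these bounds prove Theorems~\ref{thm:book} and~\ref{thm:k4}.

\end{document}
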